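\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{theorem}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Artin's list for log symplectic Poisson fields}
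\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a birational decomposition theorem for projective log symplectic varieties of any dimension. Their Poisson fields are exactly the finite index Poisson subfields of the fields of products of three kinds of pieces: torus torsors over abelian varieties, irreducible symplectic varieties, and Fano varieties from finitely many families in each dimension. For rationally connected varieties the index can be bounded in terms of the dimension.
\end{abstract}

\maketitle

\section*{Introduction}

Artin conjectured that the division algebra of a noncommutative projective surface belongs to a short list \cite{Ar}. With a Poisson form of this conjecture in mind, Huang, Tang, Wang and Zhang introduced Poisson valuations and used them to separate the basic Poisson fields of transcendence degree two \cite{HTWZ}; see also \cite{GZ}. The Poisson fields that correspond to Artin's list are those whose bracket is regular on a projective model. For surfaces these are classified \cite{BM}, \cite[Section 2]{Py}.

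This paper gives a list in every dimension, up to finite index, for the fields whose symplectic form has logarithmic poles. Poisson valuations enter in a constructive way: at the main step of the proof, a field is embedded in the associated graded field of one of its valuations.

\subsection{Definitions}
We work over $\CC$, and all Poisson fields are finitely generated. A Poisson field $K$ is {\it symplectic} if its bivector $\pi$ is nondegenerate. We then write $2n$ for its transcendence degree and put
$$\omega:=\pi^{-1},\qquad \Theta:=\omega^n.$$
The bracket extends uniquely to each finite extension of $K$.

\begin{definition}\label{def0.1}
Let $K$ be a symplectic Poisson field.
\begin{enumerate}
\item[(1)] A {\it Poisson model} of $K$ is a normal projective variety $X$ with $\CC(X)=K$ such that $\cO_X$ is closed under the bracket. Its {\it degeneracy divisor} is the effective anticanonical divisor $D_X:=-\dv\Theta$.
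\item[(2)] We call $K$ and $X$ {\it log symplectic} if the pair $(X,D_X)$ is log canonical.
\end{enumerate}
\end{definition}

Condition (2) does not depend on the Poisson model [Lemma \ref{lem1.3}]. Neither smoothness of $X$ nor normal crossings of $D_X$ is required.

\begin{definition}\label{def0.2}
The entries of our list are the following.
\begin{enumerate}
\item[(1)] A {\it symplectic torsor} is a torsor $P\to A$ under a torus $T$ over an abelian variety $A$, with a $T$-invariant symplectic form on $P$. Either $T$ or $A$ may be trivial.
\item[(2)] An {\it irreducible symplectic variety} is a normal projective variety with canonical singularities and a symplectic form on its smooth locus, such that this form generates the algebra of reflexive forms on every quasi-\'etale cover.
\item[(3)] A {\it Fano block} is a log symplectic, $\QQ$-factorial, terminal Fano variety $F$ of Picard number one and dimension at least four such that $\Aut(F,D_F)$ is finite.
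\end{enumerate}
A Poisson field is {\it standard} if it is the function field of a Poisson product
$$P\times V_1\times\cdots\times V_r\times F_1\times\cdots\times F_s\qquad(r,s\geq0),$$
where $P$ is as in (1), the $V_i$ are as in (2), and the $F_j$ are as in (3).
\end{definition}

The field of a symplectic torsor is $\CC(A)(t_1,\dots,t_c)$, with a translation invariant bracket on $A$ and with
$$\{t_i,f\}=\delta_i(f)\,t_i,\qquad \{t_i,t_j\}=q_{ij}\,t_it_j\qquad(f\in\CC(A))$$
for some derivations $\delta_i$ and elements $q_{ij}$ of $\CC(A)$. When $A$ is a point it is the field of a Poisson torus.

\subsection{Results}

\begin{theorem}[Theorem \ref{thm7.1}]\label{thm0.3}
A Poisson field is log symplectic if and only if it is a Poisson subfield of finite index in a standard field.
\end{theorem}

So every projective log symplectic variety is dominated by a product as in Definition \ref{def0.2}, through a generically finite rational Poisson map. The next result bounds both the Fano blocks and the degree of this map.

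\begin{theorem}[Theorem \ref{thm7.3}]\label{thm0.4}
Fix $n\geq1$.
\begin{enumerate}
\item[(1)] The Fano blocks of dimension at most $2n$, with their brackets, lie in finitely many algebraic families.
\item[(2)] There is an integer $N(n)$ with the following property. Let $K$ be log symplectic of transcendence degree $2n$, and suppose that its smooth projective models have $h^{2,0}=0$. Then $K$ has index at most $N(n)$ in a standard field $\CC(P\times F_1\times\cdots\times F_s)$.
\end{enumerate}
\end{theorem}

In particular, a rationally connected log symplectic variety has a cover of bounded degree that is birational to the product of an abelian variety, a projective space, and a Fano variety from a bounded family.

\begin{corollary}[Corollary \ref{cor7.4}]\label{cor0.5}
A log symplectic field of transcendence degree four has finite index in the field of a symplectic torsor, a product of a two-dimensional symplectic torsor and a K3 surface, a product of two K3 surfaces, an irreducible symplectic fourfold, or a Fano block.
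\end{corollary}

Table 1 places the log symplectic fields studied in \cite{HTWZ} on the list. The Sklyanin field is rational and is not a $K_q$ \cite[Corollary 6.4]{HTWZ}, so the finite extension in Theorem \ref{thm0.3} cannot be omitted.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
Poisson field & Symplectic torsor & Index\\ \hline
$q$-skew field $K_q$ & $\Gm^2$ & 1\\
Nondegenerate Poisson torus & $\Gm^{2n}$ & 1\\
Graded elliptic field & $\Gm$-torsor over an elliptic curve & 1\\
Sklyanin field & $\Gm$-torsor over an elliptic curve & 2\\ \hline
\end{tabular}
\vskip 1em
\caption{Some log symplectic fields and standard fields containing them}
\end{table}

\subsection{Method and earlier work}
When $D_X=0$, the decomposition follows from the singular Beauville--Bogomolov theorem of Druel, Greb--Guenancia--Kebekus and H\"oring--Peternell \cite{HP}, which we use. That theorem does not extend to log canonical Calabi--Yau pairs, even birationally \cite{BFPT}, although R\"osler has a positive result on the Albanese map in the presence of a torus action \cite{Ro}. On the Poisson side, Druel, Pereira, Pym and Touzet split off a compact symplectic leaf with finite fundamental group \cite{DPPT}. Classification results for log symplectic Fano manifolds, under assumptions on the singularities of $D_X$, are given in \cite{LP} and surveyed in \cite[Section 5]{Py}.

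Applying the minimal model program to Poisson varieties is a known idea \cite[Section 1.3]{Py}. So are the descent of a bracket along a contraction \cite{Po} and the use of Hamiltonian flows to trivialize a family over a symplectic base, as in \cite{DPPT}. The difficulty is that the base of a Mori fibration can have a degenerate bracket, and then the fibers can vary in moduli. We therefore run the program on the quotient by a torus $T$ of symmetries. If the Mori fiber has infinitesimal symmetries, we embed $K$ in an associated graded field on which a larger torus acts [Proposition \ref{pro3.1}]. If it has none, we descend the $T$-torsor to the base. The descended torsor is symplectic, and the fiber splits off [Proposition \ref{pro4.1}].

\begin{remark}\label{rem0.6}
The results have the following limits.
\begin{enumerate}
\item[(1)] The Weyl Poisson field and the fields of cotangent bundles are not log symplectic, and are not covered.
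\item[(2)] We bound the Fano blocks but do not enumerate them.
\item[(3)] We make no claim about division algebras.
\end{enumerate}
\end{remark}

\section{Preliminaries}

This section collects what we need about logarithmic forms and birational geometry. We follow \cite{KM} for singularities of pairs and for the discrepancy $a(E,Y,\Delta)$. An open set is {\it big} if its complement has codimension at least two.

A {\it divisor of $K$} is a prime divisor $E$ on a normal model of $K$, identified with its valuation $\ord_E$. Let $\Lambda_E$ be the module over the local ring $\cO_E$ generated by the forms $da/a$ with $a\in K^\times$. It is the stalk of $\Omega^1(\log E)$. A rational $p$-form is {\it logarithmic} if it lies in $\bigwedge^p\Lambda_E$ for every divisor $E$ of $K$. For a form regular on a smooth variety, this means that it has logarithmic poles on a normal crossings compactification.

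\begin{lemma}\label{lem1.1}
\begin{enumerate}
\item[(1)] Let $L/K$ be finite. A form on $K$ is logarithmic if and only if it is logarithmic on $L$. If $E'$ lies over $E$ with ramification index $e$, then $\ord_{E'}\alpha+1=e(\ord_E\alpha+1)$ for every nonzero top form $\alpha$ on $K$.
\item[(2)] Let $\alpha$ be logarithmic and regular on a smooth variety $U$. Then its restriction to a smooth subvariety is logarithmic, and $\alpha$ is invariant under every connected algebraic group acting on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In characteristic zero, $\Lambda_{E'}=\Lambda_E\otimes\cO_{E'}$.

(2) The logarithmic $p$-forms regular on $U$ are functorial in $U$ and inject into $H^p(U,\CC)$ \cite[3.2.13--3.2.14]{De}. A connected group acts trivially on cohomology.
\end{proof}

A discrete valuation $\nu$ of $K$ over $\CC$ is a {\it Poisson valuation} if $\nu(\{a,b\})\geq\nu(a)+\nu(b)$ for all $a,b$. Then $\gr_\nu K$ is a Poisson domain, whose fraction field is denoted $Q(\gr_\nu K)$ \cite{HTWZ}. For symplectic $K$, we call a divisor $E$ {\it polar} if $\ord_E\Theta=-1$. We call it {\it symplectic} if $\omega$ is regular and nondegenerate at its generic point.

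\begin{lemma}\label{lem1.2}
Suppose that $\omega$ is logarithmic, and let $E$ be a divisor of $K$.
\begin{enumerate}
\item[(1)] We have $\ord_E\Theta\geq-1$. The divisor $E$ is polar if and only if $\omega$ is a perfect pairing on $\Lambda_E^\vee$, if and only if $\ord_E$ is a Poisson valuation.
\item[(2)] The ring $\cO_E$ is closed under the bracket if and only if $E$ is polar or symplectic.
\item[(3)] In the setting of Lemma \ref{lem1.1}(1), $E'$ is polar if and only if $E$ is polar, and $E'$ is symplectic if and only if $E$ is symplectic and $e=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The form $\omega$ is integral on $\Lambda_E^\vee$, and its Pfaffian has order $\ord_E\Theta+1$. The valuation is Poisson exactly when $\omega^{-1}$ is integral on $\Lambda_E$, that is, when this Pfaffian is a unit.

(2) One direction follows from (1). Suppose that $\pi$ is regular at $E$ and that $E$ is not polar. Then both $\pi^n$ and $\Theta$ are regular at $E$, so $\pi$ is nondegenerate there.

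(3) This follows from the formula in Lemma \ref{lem1.1}(1), since $\cO_E\to\cO_{E'}$ is essentially \'etale when $e=1$.
\end{proof}

On a normal variety, regularity of the bracket can be checked in codimension one. So, if $\omega$ is logarithmic, a normal projective model is a Poisson model exactly when each of its prime divisors is polar or symplectic.

\begin{lemma}\label{lem1.3}
Let $X$ be a Poisson model of $K$.
\begin{enumerate}
\item[(1)] The pair $(X,D_X)$ is log canonical if and only if $\omega$ is logarithmic.
\item[(2)] Suppose that these conditions hold, and that $L/K$ is finite and unramified over the symplectic divisors of $X$. Then $L$ is log symplectic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $a(E,X,D_X)=\ord_E\Theta$, which gives one direction. Suppose that the pair is log canonical. Then $D_X$ is reduced. Hamiltonian vector fields preserve $\Theta$, so they are tangent to $D_X$. Hence in codimension one $\pi$ is a section of $\bigwedge^2T_X(-\log D_X)$ with unit Pfaffian, and $\omega$ is a reflexive logarithmic form on $(X,D_X)$. By \cite[Theorem 1.5]{GKKP} it has logarithmic poles on a log resolution.

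(2) By Lemma \ref{lem1.2}, the normalization of $X$ in $L$ is a Poisson model.
\end{proof}

\begin{lemma}\label{lem1.4}
Let $G$ be a finite abelian group and let $W_1,\dots,W_m$ be smooth varieties. A $G$-torsor over a big open subset of $\prod W_j$ is a sum of torsors pulled back from the $W_j$. In particular, it is trivialized by a product of connected finite \'etale covers of the $W_j$.
\end{lemma}

\begin{proof}
The first homology group of the open subset is $\bigoplus H_1(W_j,\ZZ)$.
\end{proof}

We will use the following published results.

\begin{theorem}\label{thm1.5}
Let $Y$ be a normal projective variety.
\begin{enumerate}
\item[(1)] \cite[Section 1.4]{Ko} A log canonical pair $(Y,\Delta)$ has a $\QQ$-factorial dlt modification that extracts only divisors of discrepancy $-1$. It can be chosen to contain any given such divisor.
\item[(2)] \cite[Corollary 1.4.3]{BCHM} If $Y$ is klt, any set of exceptional divisors with $a(E,Y)\leq0$ is the set of exceptional divisors of a $\QQ$-factorial projective modification.
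\item[(3)] \cite[Corollary 1.3.3]{BCHM} If $Y$ is $\QQ$-factorial and klt and $K_Y$ is not pseudoeffective, some minimal model program ends with a Mori fiber space.
\item[(4)] \cite[Theorem 1.4]{GKKP} On any klt open subset of $Y$, a form that is regular on the smooth locus is regular on a resolution.
\item[(5)] \cite[Theorem 1.5]{HP} If $Y$ is klt and $K_Y\equiv0$, then $Y$ has a quasi-\'etale cover that is a product of an abelian variety, irreducible symplectic varieties and Calabi--Yau varieties of dimension at least three. The latter have no reflexive $1$-forms or $2$-forms.
\item[(6)] \cite{Go} A $\QQ$-factorial dlt pair $(Y,\Delta)$ with numerical dimension $\kappa_\sigma(K_Y+\Delta)=0$ has a minimal model, on which the log canonical divisor is numerically trivial.
\item[(7)] \cite[Theorem 1.1]{Bi} Fano varieties of a fixed dimension with canonical singularities form a bounded family.
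\end{enumerate}
\end{theorem}

\section{Torus models and associated graded fields}

In this section we introduce the models on which the induction is run. The following is in force through Section 5.

\begin{hypothesis}\label{hyp2.1}
The Poisson field $K$ is symplectic and $\omega$ is logarithmic.
\end{hypothesis}

\begin{definition}\label{def2.2}
Let $T=\Gm^c$. A {\it $T$-model} of a symplectic field $K$ consists of a normal projective variety $Y$, a reduced divisor $\Delta$ on $Y$, and a $T$-torsor $U\to Y_0$ over a smooth big open subset $Y_0$ of $Y\setminus\Delta$, with $\CC(U)=K$, such that:
\begin{enumerate}
\item[(a)] the form $\omega$ is regular, nondegenerate and $T$-invariant on $U$;
\item[(b)] $\dv\Theta_Y=-\Delta$, where the top form $\Theta_Y$ on $Y$ is defined by
\begin{equation}\label{E2.2.1}\tag{E2.2.1}
\Theta=\frac{dt_1}{t_1}\wedge\cdots\wedge\frac{dt_c}{t_c}\wedge\Theta_Y .
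\end{equation}
\end{enumerate}
Here $t_1,\dots,t_c$ are {\it fiber coordinates}, that is, the coordinates of a rational trivialization of $U$.
\end{definition}

The form $\Theta_Y$ does not depend on the trivialization. If $E$ is a divisor of $\CC(Y)$ and $\nu$ is the Gauss extension of $\ord_E$ to $K=\CC(Y)(t_1,\dots,t_c)$, then
$$\nu(\Theta)=\ord_E\Theta_Y=a(E,Y,\Delta).$$
Thus $K_Y+\Delta\sim0$, and $(Y,\Delta)$ is log canonical by Hypothesis \ref{hyp2.1}. For $T=1$, a $T$-model amounts to a Poisson model.

Two operations turn a $T$-model into another one, after shrinking $Y_0$. One is a modification of $Y$ that extracts only poles of $\Theta_Y$. The other is a birational contraction of $Y$.

\begin{lemma}\label{lem2.3}
If $K$ has a $T$-model, then it has one with the following properties.
\begin{enumerate}
\item[(1)] The variety $Y$ is $\QQ$-factorial and canonical. It is terminal if $T=1$.
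\item[(2)] Either $\Delta=0$, or there is a Mori fibration $\rho:Y\to B$. In the second case, if $T=1$ and $n=1$, then $B$ is a curve.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{thm1.5}(1) we may assume that $Y$ is $\QQ$-factorial and klt. For an exceptional divisor $E$, the number
$$\ord_E\Theta_Y=a(E,Y)-\ord_E\Delta$$
is an integer and is at least $-1$. So every $E$ with $a(E,Y)<0$ is a pole of $\Theta_Y$. Extracting all of these gives a canonical $T$-model.

If $T=1$, we also extract the divisors with $a(E,Y)=0$, which makes $Y$ terminal. If such an $E$ is not polar, then $\ord_E\Theta=0$ and the center of $E$ is not contained in $\Delta$. By Theorem \ref{thm1.5}(4), $\omega$ is regular at $E$. Hence $E$ is symplectic, and we still have a Poisson model.

If $\Delta\neq0$, then $K_Y\sim-\Delta$ is not pseudoeffective, and we apply Theorem \ref{thm1.5}(3). The program preserves (1). If $T=1$, $n=1$ and it ends with $\PP^2$, we blow up a smooth point of $\Delta$. The exceptional curve is symplectic, and the new surface is ruled over $\PP^1$.
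\end{proof}

\begin{proposition}\label{pro2.4}
Let $(Y,\Delta,U)$ be a $T$-model of $K$, and let $E$ be a divisor of $\CC(Y)$ with $\ord_E\Theta_Y=-1$. Let $\nu$ be the Gauss extension of $\ord_E$ for some choice of fiber coordinates. Then $\nu$ is a Poisson valuation, and $Q(\gr_\nu K)$ is a symplectic field with a $(T\times\Gm)$-model.
\end{proposition}

\begin{proof}
The first claim is Lemma \ref{lem1.2}(1). By Theorem \ref{thm1.5}(1) we may assume that $(Y,\Delta)$ is dlt and that $E$ is a component of $\Delta$. We use adjunction \cite[Sections 4.1 and 4.2]{Ko}. The variety $E$ is normal, and the residue of $\Theta_Y$ on $E$ has divisor $-\Delta_E$, where $\Delta_E$ is the different. The coefficients of $\Delta_E$ are integers in $[0,1]$, so $\Delta_E$ is reduced. At a codimension one point of $E$ outside $\Delta_E$, the variety $Y$ is smooth and $\Delta=E$. So there is a smooth open set $Y'\subseteq Y$ such that $E_0:=\Delta\cap Y'$ is a smooth big open subset of $E\setminus\Delta_E$.

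Extend $U$ to a $T$-torsor $\overline U\to Y'$ that is trivialized by the given fiber coordinates at the generic point of $E$. Let $\overline E$ be the preimage of $E_0$, so that $\nu=\ord_{\overline E}$. By Lemma \ref{lem1.2}(1), $\pi$ is a nondegenerate section of $\bigwedge^2T_{\overline U}(-\log\overline E)$ in codimension one, and hence everywhere.

Let $N$ be the normal bundle of $\overline E$ with its zero section removed. It is a $(T\times\Gm)$-torsor over $E_0$ with function field $Q(\gr_\nu K)$. The bundle $T_{\overline U}(-\log\overline E)|_{\overline E}$ is the bundle of $\Gm$-invariant vector fields on $N$, and the associated graded bracket is the restriction of $\pi$. Hence this bracket is invariant and nondegenerate on $N$. Up to sign, the form on $E$ defined by \eqref{E2.2.1} is the residue of $\Theta_Y$. Thus $(E,\Delta_E,N)$ is a $(T\times\Gm)$-model.
\end{proof}

\section{Embedding in an associated graded field}

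In this section and the next, $(Y,\Delta,U)$ is a $T$-model as in Lemma \ref{lem2.3}, with a Mori fibration $\rho:Y\to B$. For a general or geometric generic fiber $F$, put
$$\Delta_F:=\Delta|_F,\qquad F^\circ:=F_\reg\setminus\Delta_F.$$
Then $F$ is a canonical Fano variety, $(F,\Delta_F)$ is log canonical, and $\Aut(F,\Delta_F)$ is a linear algebraic group. We first treat the case where this group is infinite.

\begin{proposition}\label{pro3.1}
Suppose that $\Aut(F,\Delta_F)$ is infinite. Then there is a Poisson valuation $\nu$ such that $K$ embeds as a Poisson subfield of finite index in $Q(\gr_\nu K)$, and the latter has a $(T\times\Gm)$-model. The index is at most the largest order of a finite subgroup of $GL_{2n}(\ZZ)$.
\end{proposition}

\begin{proof}
Put $k=\CC(B)$. Let $F$ be the geometric generic fiber, and let $S$ be the identity component of $\Aut(F,\Delta_F)$. Both are defined over $k$.

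Step 1: $S$ is a torus. The form $\Theta_Y$ induces a top form $\Theta_F$ on $F$ with divisor $-\Delta_F$. It is logarithmic because $(F,\Delta_F)$ is log canonical. Since $\overline k$ is abstractly isomorphic to $\CC$, Lemma \ref{lem1.1}(2) shows that $\Theta_F$ is $S$-invariant. Suppose that $S$ contains $\mathbb G_a$. Then $\overline k(F)=\kappa(x)$, where $\mathbb G_a$ fixes $\kappa$ and translates $x$. So $\Theta_F=dx\wedge\alpha$ with $\alpha$ defined over $\kappa$. This has a double pole at $x=\infty$, a contradiction.

Step 2: a larger torus acts on a finite extension. Choose a primitive cocharacter $\lambda$ of $S$, and let $k'$ be its field of definition. The Galois group of $k$ acts on the cocharacter lattice through a finite group, which bounds $[k':k]$ as claimed. Put
$$M:=\CC(Y)\otimes_kk',\qquad L:=K\otimes_kk'.$$
These are fields, since $k$ is algebraically closed in $K$.

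The torsor $U$ extends to a $T$-torsor over $F^\circ_{k'}$. Line bundles on a smooth variety can be linearized for an action of a split torus \cite{Br}, so the action of $\lambda$ lifts to this torsor. After spreading out, $T^+:=T\times\Gm$ acts faithfully on a smooth complex variety with function field $L$ on which $\omega$ is regular. By Lemma \ref{lem1.1}, $T^+$ preserves $\omega$.

Write $L=\kappa(x,u_1,\dots,u_c)$, where now $\kappa=L^{T^+}$, the $u_i$ are fiber coordinates fixed by $\Gm$, and $x\in M$ has weight one for $\Gm$. Then $M=\kappa(x)$. Let $\mu$ be the $x$-adic valuation of $L$ over $\kappa(u_1,\dots,u_c)$. The bracket is homogeneous of degree zero in $x$, so $\mu$ is a Poisson valuation and
\begin{equation}\label{E3.1.1}\tag{E3.1.1}
Q(\gr_\mu L)\cong L
\end{equation}
as Poisson fields.

Step 3: $K$ is $\mu$-adically dense in $L$. Let $k''/k$ be a finite Galois extension that splits $S$. Every primitive cocharacter $\lambda'$ defines a valuation $\mu_{\lambda'}$ of $k''(F)$, namely the order at $s=0$ of $f\circ\lambda'(s)$. For $\lambda'=\lambda$ it extends $\mu|_M$. An $S$-eigenfunction of weight $\chi$ has value $\langle\chi,\lambda'\rangle$, and all weights occur because $S$ acts faithfully. So $\mu_{\lambda'}$ determines $\lambda'$.

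It follows that the decomposition group of $\mu_\lambda$ in $\Gal(k''/k)$ is the stabilizer of $\lambda$, which is $\Gal(k''/k')$. Thus $M$ is the decomposition field. The extension $M/\CC(Y)$ therefore has ramification index and residue degree one at $\mu$, so $\CC(Y)$ is dense in $M$. Since $L=KM$, the field $K$ is dense in $L$.

Step 4: conclusion. Put $\nu:=\mu|_K$. By Step 3, $\gr_\nu K=\gr_\mu L$. With \eqref{E3.1.1} this gives
$$K\subseteq L\cong Q(\gr_\nu K).$$
The restriction of $\nu$ to $\CC(Y)$ is $\ord_E$ for a divisor $E$. The form $\Theta_Y$ is $\Gm$-invariant on $M$, so it is the product of $dx/x$ and a top form of $\kappa$. Hence $\ord_E\Theta_Y=-1$.

Choose fiber coordinates $t_i\in K$. Then $t_i/u_i\in M$. After multiplying $t_i$ by an element of $\CC(Y)$, we may assume that $\mu(t_i/u_i)=0$. The residues of the $t_i$ are then algebraically independent over $\kappa$, so $\nu$ is the Gauss extension of $\ord_E$. Proposition \ref{pro2.4} now gives the $(T\times\Gm)$-model.
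\end{proof}

\begin{remark}
The extension $L/K$ can ramify along symplectic divisors of the given model, so Lemma \ref{lem1.3}(2) does not apply to it. This happens already for the Sklyanin field. It is the valuation $\nu$ that supplies a model of $L$.
\end{remark}

\section{Splitting off the fiber}

We keep the notation of Section 3 and turn to the other case.

\begin{proposition}\label{pro4.1}
Suppose that $\Aut(F,\Delta_F)$ is finite for a general fiber $F$. Then $H_1(F^\circ,\ZZ)$ is finite, and $K$ has an extension of degree at most
$$|\Aut(F,\Delta_F)|\cdot|H_1(F^\circ,\ZZ)|$$
that is the field of a Poisson product $F'\times R'$. Here $\CC(F')$ and $\CC(R')$ are log symplectic, and $\dim F'=\dim F$.
\end{proposition}

\begin{proof}
Step 1: descent of the torsor. The torsor $U$ is given by Weil divisors $L_1,\dots,L_c$ on $Y$. The variety $Y$ is $\QQ$-factorial, $\rho$ has relative Picard number one, and $\Delta$ is $\rho$-ample. By \cite[Theorem 3.7(4)]{KM} there are integers $m>0$ and $a_i$, and Cartier divisors $M_i$ on $B$, with
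$$mL_i\sim a_i\Delta+\rho^*M_i.$$
Let $T[m]$ be the $m$-torsion subgroup of $T$, and let $R\to B$ be the $T/T[m]$-torsor given by the $M_i$. Put $X:=Y\times_BR$, and let $\Delta_X$ be the preimage of $\Delta$. Then $X$ is normal, and $U/T[m]$ is a big open subset of $X\setminus\Delta_X$.

The form $\omega$ descends to $\CC(X)$. Each prime divisor of $X$ is symplectic or polar, so $X$ is a Poisson variety by Lemma \ref{lem1.2}(2). The projection $\sigma:X\to R$ is projective and satisfies $\sigma_*\cO_X=\cO_R$. Hence $R$ has a $T$-invariant Poisson bivector $\pi_R$ for which $\sigma$ is a Poisson map.

Step 2: $\pi_R$ is generically nondegenerate. Let $r\in R$ be general, and let $h$ be a function near $r$ such that $dh(r)$ lies in the kernel of $\pi_R$. The Hamiltonian vector field of $\sigma^*h$ is regular near $F=\sigma^{-1}(r)$ and is tangent to $F$. It preserves $\Theta$, so it is also tangent to $\Delta_X$. Since $\Aut(F,\Delta_F)$ is finite, it vanishes on $F$. At a general point of $F$ the map $\sigma$ is smooth and $\pi$ is nondegenerate. Therefore $dh(r)=0$.

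Step 3: the splitting. Let $R_0$ be the open set where $R$ is smooth and $\pi_R$ is nondegenerate. On $R_0$ the Hamiltonian vector fields of local functions span the tangent bundle. They lift to vector fields on $X$ tangent to $\Delta_X$. As $\sigma$ is proper, their flows show that $(X,\Delta_X)$ is analytically locally trivial over $R_0$. So the scheme of isomorphisms from $(F,\Delta_F)$ to the fibers is a finite \'etale $\Aut(F,\Delta_F)$-torsor over $R_0$. Over a connected component $R_1$ of it, the pair becomes $(F\times R_1,\Delta_F\times R_1)$.

On this product, the component of $\pi$ in $T_F\otimes T_{R_1}$ consists of vector fields on $F$ tangent to $\Delta_F$, so it is zero. Hence
$$\omega=\omega_F+\omega_R,$$
where $\omega_R=\pi_R^{-1}$ and $\omega_F$ is a family of $2$-forms on $F$ parametrized by $R_1$. Since $\omega$ and $\omega_R$ are closed, this family is constant. Restricting to slices and using Lemma \ref{lem1.1}, we see that $\omega_F$ and $\omega_R$ are logarithmic.

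Thus $F$ is log symplectic with degeneracy divisor $\Delta_F$. Compactify $R$ to the fiber product $\overline R$ of the bundles $\PP(\cO\oplus\cO(M_i))$ over $B$. The added divisors are polar because $\omega_R$ is $T$-invariant. So $\overline R$ is log symplectic, and its symplectic divisors are those that meet $R_0$.

Step 4: the cover. The $T[m]$-torsor $U\to U/T[m]$ pulls back to a big open subset of $F^\circ\times R_1$. By Lemma \ref{lem1.4} it is the sum of a torsor $\alpha_F$ on $F^\circ$ and a torsor $\alpha_R$ on $R_1$. Let $F'$ and $R'$ be connected components of $\alpha_F$ and $\alpha_R$. Then $K$ embeds in $\CC(F'\times R')$ as a Poisson subfield. The fields $\CC(F')$ and $\CC(R')$ are log symplectic by Lemma \ref{lem1.3}(2), applied to $F$ and $\overline R$.

Step 5: the degree. A logarithmic $1$-form regular on $F^\circ$ corresponds under $\omega_F$ to a vector field on $F$ tangent to $\Delta_F$, so it is zero. Also $H^1(\cO)=0$ on a resolution of the canonical Fano variety $F$. Hence $H^1(F^\circ,\CC)=0$ by \cite{De}, and $H_1(F^\circ,\ZZ)$ is finite.

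A field that trivializes both $\alpha_F+\alpha_R$ and $\alpha_F$ also trivializes $\alpha_R$. So $\CC(F'\times R')$ is obtained from $K$ by adjoining first $\CC(R_1)$ and then $\CC(F')$. These two steps have degrees at most $|\Aut(F,\Delta_F)|$ and $|H_1(F^\circ,\ZZ)|$.
\end{proof}

\section{Torus models without boundary}

This section treats the case $\Delta=0$. The point is that the torsor must come from the abelian factor of $Y$.

\begin{proposition}\label{pro5.1}
Suppose that $K$ has a $T$-model as in Lemma \ref{lem2.3} with $\Delta=0$. Then $K$ has finite index in a standard field $\CC(P\times V_1\times\cdots\times V_r)$. This field can be chosen so that either $r>0$ or the index is bounded in terms of $n$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm1.5}(5) there is a quasi-\'etale cover $A\times V\to Y$, where $A$ is abelian and $V=\prod V_j$ is a product of irreducible symplectic and Calabi--Yau varieties. We pull $U$ back and extend it to a torsor over $A\times V_\reg$, again called $U$. The form $\omega$ is symplectic on it.

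Case 1: $V$ is a point. Then $U$ is a symplectic torsor. The Galois closure of $A\to Y$ is \'etale over $A$ by purity, so we may assume that the cover is Galois. After dividing $A$ by the translations in the Galois group, this group acts faithfully on $H^1(A,\ZZ)$. Its order is then bounded in terms of $n$.

Case 2: $V$ is not a point. We have $H^0(V_\reg,\Omega^1)=0$, so $H^1(\cO)$ vanishes on $V$ and on a resolution $\widetilde V$. In particular, $\Pic(A\times V)=\Pic A\times\Pic V$. Since $Y$ is $\QQ$-factorial, for some $m$ the quotient $U/T[m]$ extends to a torsor over all of $A\times V$ under $T_1:=T/T[m]$. This torsor is the sum of torsors $P_1\to A$ and $P_2\to V$. We claim that $P_2$ has finite order.

Fix $a\in A$. Let $\mathfrak g$ be the fiber at $a$ of the bundle of $T_1$-invariant vector fields on $P_1$. Let $\mathcal A$ be the corresponding bundle for $U/T[m]$, restricted to $\{a\}\times V_\reg$. There is an exact sequence
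\begin{equation}\label{E5.1.1}\tag{E5.1.1}
0\to\mathfrak g\otimes\cO\to\mathcal A\to T_{V_\reg}\to0,
\end{equation}
which is the pushout of the Atiyah sequence of $P_2$ along $\operatorname{Lie}T_1\subseteq\mathfrak g$. The form $\omega$ is a perfect pairing on $\mathcal A$. Its restriction to $\mathfrak g\otimes\cO$ is constant, because $V_\reg$ has only constant functions. If $\xi\in\mathfrak g$ lies in the radical of this restriction, then $\omega(\xi,-)$ is a $1$-form on $V_\reg$. This form is zero, so $\xi=0$. Hence the orthogonal complement of $\mathfrak g\otimes\cO$ splits \eqref{E5.1.1}.

It follows that $P_2$ has a regular connection over $V_\reg$. Applying Theorem \ref{thm1.5}(4) to the local connection forms, we obtain a regular connection over $\widetilde V$. So the line bundles that define $P_2$ have zero Chern class in $H^2(\widetilde V,\CC)$. Since $H^1(\widetilde V,\cO)=0$ and $\Pic V$ injects into $\Pic\widetilde V$, they have finite order. This proves the claim.

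After replacing $m$ by a multiple, we have $U/T[m]=P_1\times V_\reg$. Since $\omega$ is $T_1$-invariant and the $V_j$ have no reflexive $1$-forms, the K\"unneth formula shows that $\omega$ is a sum of forms on $P_1$ and on the $V_j$. Each summand is nondegenerate, so no $V_j$ is Calabi--Yau. By Lemma \ref{lem1.4}, $U$ is dominated by a product of connected finite \'etale covers of $P_1$ and of the $(V_j)_\reg$.

A quasi-\'etale cover of an irreducible symplectic variety is irreducible symplectic. It remains to consider a connected finite \'etale cover $P\to P_1$. The action of $T_1$ lifts to a faithful action on $P$ of an isogenous torus. An element with a fixed point maps to $1$ in $T_1$, so it is a deck transformation with a fixed point and is trivial. The action is therefore free. The quotient is \'etale over $A$, hence abelian. Thus $P$ is a symplectic torsor.
\end{proof}

\section{Subfields of finite index}

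The converse direction of Theorem \ref{thm0.3} rests on the following statement of L\"uroth type.

\begin{proposition}\label{pro6.1}
A Poisson subfield $K$ of finite index in a log symplectic field $L$ is log symplectic.
\end{proposition}

\begin{proof}
The field $K$ is symplectic, and its form is logarithmic by Lemma \ref{lem1.1}(1). We must find a Poisson model.

Let $X_L$ be a Poisson model of $L$. A rational map from $X_L$ to a projective model of $K$ contracts only finitely many divisors, and their valuations restrict to divisors of $K$. So there is a smooth projective model $X$ of $K$ such that every prime divisor of $X_L$ dominates a divisor of $X$. After further blowups, the non-symplectic divisors of $X$ have simple normal crossings. Write their sum as $\Delta+Z$, where $\Delta$ is the sum of the polar ones.

Take a resolution $g:W\to X_L$ on which the map to $X$ becomes a morphism $f$. A component of $f^*Z$ that is not $g$-exceptional is a divisor of $X_L$, so it is polar or symplectic and dominates a component of $Z$. This contradicts Lemma \ref{lem1.2}(3). Hence $f^*Z$ is $g$-exceptional, and $\kappa_\sigma(Z)=\kappa_\sigma(f^*Z)=0$ \cite[Chapter V]{Na}.

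The pair $(X,\Delta+\frac12Z)$ is dlt, and
$$K_X+\Delta+\tfrac12Z\sim_\QQ\dv\Theta+\Delta+\tfrac12Z.$$
The right side is effective with support $Z$, so its numerical dimension is zero. By Theorem \ref{thm1.5}(6), there is a birational contraction $X\dashrightarrow X'$ after which this effective divisor is numerically trivial, hence zero. So $Z$ is contracted, and every prime divisor of $X'$ is polar or symplectic. Thus $X'$ is a Poisson model.
\end{proof}

\section{Classification and applications}

We now prove the results stated in the introduction.

\subsection{The classification}

\begin{theorem}\label{thm7.1}
A Poisson field is log symplectic if and only if it is a Poisson subfield of finite index in a standard field.
\end{theorem}

\begin{proof}
A symplectic torsor has a compactification that is a $(\PP^1)^c$-bundle over $A$, and its invariant form is logarithmic and nondegenerate along the boundary. The other factors in Definition \ref{def0.2} are log symplectic by definition. A product of Poisson models is a Poisson model, and a sum of logarithmic forms is logarithmic. So standard fields are log symplectic, and Proposition \ref{pro6.1} gives one direction.

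For the other direction we use induction on $n$, the case $n=0$ being trivial. For fixed $n$, we prove the following by descending induction on $\dim T\leq2n$: {\it a field that satisfies Hypothesis \ref{hyp2.1} and has a $T$-model has finite index in a standard field.} The theorem is the case $T=1$. Choose the $T$-model as in Lemma \ref{lem2.3}.

Case 1: $\Delta=0$. Apply Proposition \ref{pro5.1}. This includes the case $\dim T=2n$.

Case 2: there is a Mori fibration with $\Aut(F,\Delta_F)$ infinite. By Proposition \ref{pro3.1}, a finite extension of $K$ has a $(T\times\Gm)$-model. It satisfies Hypothesis \ref{hyp2.1} by Lemma \ref{lem1.1}(1), so the descending induction applies.

Case 3: there is a Mori fibration with $\Aut(F,\Delta_F)$ finite and $\dim F=2n$. Then $T=1$ and $B$ is a point. By Lemma \ref{lem2.3}, $Y=F$ is terminal and $n\geq2$. So $F$ is a Fano block.

Case 4: there is a Mori fibration with $\Aut(F,\Delta_F)$ finite and $\dim F<2n$. By Proposition \ref{pro4.1}, $K$ has finite index in $\CC(F'\times R')$, where both factors have log symplectic fields of transcendence degree less than $2n$. We apply the induction on $n$ to each. A product of symplectic torsors is a symplectic torsor, so the resulting product is standard.
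\end{proof}

\subsection{Finiteness}

\begin{lemma}\label{lem7.2}
Suppose that $K$ has finite index in a standard field $L$ with an irreducible symplectic factor $V$. Then the smooth projective models of $K$ have $h^{2,0}\neq0$.
\end{lemma}

\begin{proof}
Let $H^2(K)$ be the direct limit of the groups $H^2(W,\QQ)$ over the smooth models $W$ of $K$. Let $H(K)\subseteq H^2(K)$ be the smallest mixed Hodge substructure whose complexification contains the class of $\omega$. The trace shows that $H^2(K)\to H^2(L)$ is injective, so $H(K)\cong H(L)$.

Restriction to a general slice of the product maps $H(L)$ onto $H(\CC(V))$. By Theorem \ref{thm1.5}(4), the latter is pure of weight two and has a nonzero $(2,0)$-part. So $\gr^W_2H^2(K)$ has a nonzero $(2,0)$-part. This group is a quotient of the second cohomology of any smooth projective model of $K$ \cite[3.2.17]{De}.
\end{proof}

\begin{theorem}\label{thm7.3}
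Fix $n\geq1$.
\begin{enumerate}
\item[(1)] The Fano blocks of dimension at most $2n$, with their brackets, lie in finitely many algebraic families.
\item[(2)] There is an integer $N(n)$ such that every log symplectic field of transcendence degree $2n$ with $h^{2,0}=0$ has index at most $N(n)$ in a standard field $\CC(P\times F_1\times\cdots\times F_s)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The varieties are bounded by Theorem \ref{thm1.5}(7). After stratifying the base of a bounding family, the skew biderivations of the fibers form a vector bundle. The Jacobi identity is a closed condition on it.

(2) We follow the proof of Theorem \ref{thm7.1}. Case 4 occurs at most $n-1$ times, since it increases the number of factors. On each factor, Case 2 occurs at most $2n$ times before another case does. So the number of steps is bounded, and it is enough to bound the degree of each step.

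By Lemma \ref{lem7.2}, no irreducible symplectic factor appears. So Proposition \ref{pro5.1} bounds the degree in Case 1. Proposition \ref{pro3.1} bounds it in Case 2, and Case 3 needs no extension.

In Case 4, $F$ is a canonical Fano variety of dimension less than $2n$, and $\Delta_F\in|-K_F|$. By Theorem \ref{thm1.5}(7), these pairs form a bounded family. After stratification, the varieties $F^\circ$ form topologically locally trivial families, and the groups $\Aut(F,\Delta_F)$ are the fibers of group schemes of finite type. So both finite groups in Proposition \ref{pro4.1} have bounded order.
\end{proof}

\subsection{Small transcendence degree}

\begin{corollary}\label{cor7.4}
Let $K$ be log symplectic.
\begin{enumerate}
\item[(1)] If $n=1$, then $K$ has finite index in some $K_q$, or in the field of a $\Gm$-torsor over an elliptic curve, an abelian surface, or a K3 surface.
\item[(2)] If $n=2$, then $K$ has finite index in the field of one of the varieties listed in Corollary \ref{cor0.5}.
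\end{enumerate}
\end{corollary}

\begin{proof}
Fano blocks have dimension at least four, and a two-dimensional irreducible symplectic variety is birational to a K3 surface. Both parts follow from Theorem \ref{thm7.1}.
\end{proof}

The first three rows of Table 1 follow from the definitions. The Sklyanin field has as a Poisson model a smooth cubic surface whose degeneracy divisor is a smooth plane section $E$. The curve $E$ is a bisection of any conic bundle on this surface. In Proposition \ref{pro3.1} we therefore have $S=\Gm$ and $k'=\CC(E)$, which gives the last row.

We end with two questions that the proof leaves open.

\begin{question}
Does the field of every Fano block have finite index in the field of a symplectic torsor? If so, the Fano blocks can be removed from the list.
\end{question}

\begin{question}
Is there a version of Theorem \ref{thm7.1} for symplectic fields with an arbitrary Poisson model? The group $S$ in Proposition \ref{pro3.1} then need not be a torus.
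\end{question}

\end{document}
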